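\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\tu}{\widetilde}
\newcommand{\mf}{\mathfrak}
\newcommand{\mc}{\mathcal}
\newcommand{\ms}{\mathsf}
\newcommand{\gd}{\check{\mathfrak g}}
\newcommand{\HH}{\mathbb H}
\newcommand{\Or}{\mathcal O}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\title{Unitarity of Shimura Lifts to a Nonlinear Double Cover}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\tu G$ be the nonlinear double cover of a split, simply connected, simply laced real group. We prove that the Shimura lift of every unitary spherical parameter is a unitary representation of $\tu G$. Together with the work of Adams, Barbasch, Paul, Trapa and Vogan, this determines the pseudospherical unitary dual of $\tu{Spin}(n,n)$. In types $E_6$, $E_7$ and $E_8$ it embeds the spherical unitary dual of the graded Hecke algebra into the genuine unitary dual of $\tu G$.
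\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be the split real form of a simply connected, simple, simply laced complex group, and let $\tu G$ be its nonlinear double cover. Write $\tu MA^0N$ for a Borel subgroup of $\tu G$, and fix an irreducible genuine representation $\delta$ of $\tu M$. For $\chi\in\mf a^*$, let $J(\chi)$ be the pseudospherical constituent of the principal series induced from $\delta\otimes e^{\chi/2}$. This is the \emph{Shimura lift} of the spherical representation with parameter $\chi$ (see \cite{ABPTV}). The lifts $J(\rho)$ of the trivial representation are the representations $Sh_i$ from which Tsai \cite{Ts} constructs the small representations of $\tu G$.

The basic question about this lifting is whether it preserves unitarity. Let $\mc U\subset\mf a^*$ be the set of real $\chi$ for which the spherical module of the graded Hecke algebra is unitary. By \cite{BM1,BM2}, these are also the real unitary spherical parameters of the split $p$-adic group. Our main result is the following.

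\begin{theorem}\label{main}
If $\chi\in\mc U$, then $J(\chi)$ is unitary.
\end{theorem}

For classical groups, $\mc U$ is also the set of real unitary spherical parameters of the split real linear group \cite{Ba2}. It is proved in \cite{ABPTV} that, for these groups, $J(\chi)$ can be unitary only if $\chi$ is such a parameter. So we obtain a classification.

\begin{corollary}
Suppose $G$ has type $A$ or $D$ and $\chi$ is real. Then $J(\chi)$ is unitary if and only if the spherical representation of the linear group with parameter $\chi$ is unitary.
\end{corollary}

In type $E$ the unitary spherical parameters of the real linear group are contained in $\mc U$, according to \cite{Ba1} and \cite[\S1.4]{BC}, so Theorem \ref{main} applies to them as well. We do not prove the converse of Theorem \ref{main} in type $E$.

The relation to earlier work is as follows.
\begin{enumerate}
\item[1.] The correspondence was known to be a bijection on unitary representations in type $A$ \cite{Hu,AHu} and for the metaplectic group \cite{ABPTV}. Adams and Herb \cite{AHe} defined a lifting of characters for all simply laced groups. The recent paper \cite{TWZ} treats complex classical groups, and records that no general unitarity theorem for lifting is known beyond $GL(n)$.

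\item[2.] The set $\mc U$ contains $h/2$ for every Lie triple $(e,h,f)$ in the dual Lie algebra. So each nilpotent orbit gives a genuine unitary representation with infinitesimal character $h/4$, and the principal orbit gives the $Sh_i$. For linear groups the automorphic construction of such representations is due to Miller \cite{Mi} in the exceptional cases, with uniform proofs by Kazhdan--Okounkov \cite{KO} and Hegde \cite{He}. We adapt their method. Hodge theory gives a different approach when the associated variety is rigid \cite{DM}.

\item[3.] Most of our work concerns the continuous families. The principal series of $\tu G$ reduces when a coroot takes any odd value on $\chi$, while the Hecke algebra sees only the values $\pm1$. We control the extra hyperplanes by describing intertwining operators with twisted sheaves on the flag variety of the dual group. This is suggested by the character duality of Adams and Trapa \cite{AT} and by Soergel's ideas \cite{So}, but we prove directly what we need.
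\end{enumerate}

The paper is arranged as follows. Section 2 fixes notation. In Section 3 we prove that $J(h/2)$ is unitary. Section 4 constructs the sheaves. In Section 5 we use them to locate the zeros of the intertwining operators on representations induced from $J(h/2)$. Section 6 treats parameters that are too small to meet the extra hyperplanes. In Section 7 we combine these results with the description of $\mc U$ by Barbasch and Ciubotaru \cite{BC}.

\section{Pseudospherical Principal Series}

Let $\gd$ be the dual Lie algebra, with Cartan subalgebra $\mf a^*_{\mathbb C}$. Its root system $\Phi$ consists of the coroots of $G$, and $W$ is the Weyl group. When $\chi$ is fixed, $\gd_k$ denotes the $k$-eigenspace of $\operatorname{ad}\chi$.

\subsection{Intertwining operators}
The following facts can be found in \cite{ABPTV}. Since $G$ is simply laced, $\delta$ is determined by its restriction to $Z(\tu G)$, and it extends to a pseudospherical $\tu K$-type $\mu_\delta$. Let $\mc H$ be the space of $\tu K$-finite vectors induced from $\delta$. It contains $\mu_\delta$ once.

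For a Weyl chamber $D$, let $I_D(\chi)$ be the principal series on $\mc H$ induced from $\delta\otimes e^{\chi/2}$, using the Borel subgroup attached to $D$. It is irreducible for generic $\chi$. Its constituent $J(\chi)$ is the only irreducible module that contains $\mu_\delta$ and has infinitesimal character $\chi/2$.

The extension $\mu_\delta$ gives a unitary action of $W$ on $\mc H$, with $w:I_D(\chi)\to I_{wD}(w\chi)$. Let $R_{D'|D}(\chi):I_D(\chi)\to I_{D'}(\chi)$ be the standard intertwining operator, normalized to be $1$ on $\mu_\delta$. Then
\begin{equation}\label{cocycle}
\begin{gathered}
R_{D''|D'}R_{D'|D}=R_{D''|D},\qquad R_{D'|D}(\chi)^*=R_{D|D'}(-\bar\chi),\\
wR_{D'|D}(\chi)w^{-1}=R_{wD'|wD}(w\chi).
\end{gathered}
\end{equation}
If $\operatorname{Re}\chi\in\overline D$, the image of $R_{-D|D}(\chi)$ is $J(\chi)$.

Suppose $D$ and $D'$ are separated by a single root $a$, positive on $D$. Then $R_{D'|D}(\chi)=r_a(a(\chi))$. On vectors of weight $m\in\frac12+\mathbb Z$ for the $\mf{so}(2)$ attached to $a$, the operator $r_a(z)$ is
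\begin{equation}\label{rankone}
\prod_{\substack{0<j\le 2|m|-2\\ j\equiv 2|m|-2\ (4)}}\frac{z-j}{z+j}.
\end{equation}
Thus its zeros are simple and lie at the positive odd integers, each of which occurs for some $m$. Also $r_a(0)=s_a$.

Suppose that $w$, and all roots separating $D$ from $D'$, belong to a Levi subgroup. Then $w$ and $R_{D'|D}$ are induced from the corresponding operators for its derived group. That group is a commuting product of groups of the kind we consider. So our results apply to Levi subgroups, one simple factor at a time.

\subsection{The graded Hecke algebra}
Fix a positive chamber. Let $\HH$ be the graded Hecke algebra generated by the polynomials $p$ on $\mf a^*_{\mathbb C}$ and the group elements $t_w$, $w\in W$, with
\[t_{s_a}p-s_a(p)t_{s_a}=(p-s_a(p))/a\qquad(a\text{ simple}).\]
It has the involution $*$ of \cite{BM2}. The principal series $X(\chi)=\HH\otimes\mathbb C_\chi$ is paired invariantly with $X(-\bar\chi)$, and the vectors $t_w\otimes1$ form dual bases. Its spherical vector is cyclic when $\operatorname{Re}\chi$ is dominant. We write $\pi(\chi)$ for its spherical constituent.

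Let $\chi$ be real, and let $e$ be a generic element of $\gd_1$. There is a Lie triple $(e,h,f)$ with
\[\chi=h/2+\nu,\qquad\nu\in\mf z:=Z_{\gd}(e,h,f).\]
We use three facts from the Kazhdan--Lusztig classification, transported by the Iwahori--Matsumoto involution (see \cite[\S2]{BC}). We call the images of tempered modules \emph{antitempered}.

\begin{enumerate}
\item[(H1)] Suppose a Levi subgroup of the dual group contains the triple and $\nu$, and meets every component of the centralizer of $(e,h,f,\nu)$. Then $\pi(\chi)$ is induced irreducibly from the spherical module for this Levi subgroup.
\item[(H2)] The irreducible antitempered modules with real central character are unitary, and their restrictions to $W$ are linearly independent.
\item[(H3)] Each such module is attached to a triple and has central character $h/2$. If $e$ is principal in a Levi subalgebra, the module is a summand of the module induced from the trivial module for that Levi subalgebra.
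\end{enumerate}

\section{Unipotent Parameters}

\begin{theorem}\label{unip}
For every Lie triple $(e,h,f)$ in $\gd$, the representation $J(h/2)$ is unitary.
\end{theorem}

By unitary induction we may assume that $e$ is distinguished. We take $\chi_0=h/2$ dominant; it is integral on $\Phi$. Let $W_0$ be its stabilizer, and put $\Phi_k=\{a\mid a(\chi_0)=k\}$ and $x=\chi-\chi_0$. Let $\mf I$ be the ideal of germs generated by the $W_0$-invariants that vanish at $x=0$. Put
\[q(x)=\prod_{a\in\Phi_1}a(x),\qquad q_w(x)=\prod_{a\in\Phi_1,\ wa>0}a(x).\]
The idea of the next lemma comes from \cite{KO,He}.

\begin{lemma}\label{euler}
If $q_w\notin\mf I$, then $\varpi(w\chi_0)<0$ for every fundamental weight $\varpi$ of $\gd$.
\begin{proof}
Let $\mf b$ be the Borel subalgebra with roots $\{a\mid wa<0\}$. The cohomology of the flag variety of $\gd_0$ is the quotient by $\mf I$. In it, $\pm q_w$ is the Euler class of the homogeneous bundle with fibre $\gd_1/(\gd_1\cap\mf b)$. The section defined by $e$ must therefore have a zero. After conjugating by the centralizer of $h$, we may assume $e\in\mf b$.

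Consider a $\mf b$-highest vector of weight $-w^{-1}\varpi$ in a finite dimensional representation. It is killed by $e$, so its $h$-eigenvalue is nonnegative. If the eigenvalue were zero, $f$ would kill it too. The triple would then lie in a proper parabolic subalgebra, hence in a proper Levi subalgebra, which is impossible.
\end{proof}
\end{lemma}

We use Eisenstein series on the double cover $\tu G(\mathbb A)$ over $\mathbb Q$ (see \cite{MW,LS}). The cover splits over $G(\mathbb Q)$, over $N(\mathbb A)$, and over $G(\mathbb Z_p)$ for odd $p$. Let $T$ be the split torus. The Steinberg elements $h_\alpha(t^2)$, $t\in\mathbb A^\times$, generate a $W$-stable central subgroup $T_2$ of $\tu T(\mathbb A)$, which maps isomorphically onto the squares in $T(\mathbb A)$.

Let $\mc V$ be the space of genuine functions on $N(\mathbb A)T(\mathbb Q)T_2\backslash\tu G(\mathbb A)$ that are $\mu_\delta$-isotypic, fixed by $G(\mathbb Z_p)$ for odd $p$, and fixed by a sufficiently small compact open subgroup at $2$. It is finite dimensional.

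These functions are determined by their restrictions to the places $\infty$ and $2$. There they are induced from functions on the torus modulo $T(\mathbb Z[\frac12])$ and the squares. A unit of $\mathbb Z[\frac12]$ that is a square in $\mathbb Q_2$ is a rational square. Hence $\tu M$ acts freely on this quotient, $\delta$ occurs in it, and $\mc V\ne0$.

Let $E(\varphi,\chi)$ be the Eisenstein series of $\varphi\in\mc V$ with parameter $\chi/2$. Its constant term along the Borel subgroup, at $\exp(X)k$, is
\begin{equation}\label{const}
\sum_{w\in W}e^{\la w\chi/2+\rho,X\ra}(M(w,\chi)\varphi)(k).
\end{equation}
The Gindikin--Karpelevich formula for the double cover \cite{LS} gives
\begin{equation}\label{GK}
M(w,\chi)=M_{\infty,2}(w,\chi)\prod_{a>0,\ wa<0}\frac{\zeta_{\rm odd}(a(\chi))}{\zeta_{\rm odd}(a(\chi)+1)}.
\end{equation}
Here $\zeta_{\rm odd}(z)=(1-2^{-z})\zeta(z)$, and $M_{\infty,2}$ is the intertwining integral at $\infty$ and $2$. This integral converges when all the $a(\chi)$ in the product have positive real part.

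\begin{proof}[Proof of Theorem \ref{unip}]
\emph{Construction.} The rank one operators are holomorphic and unitary at $0$. By \eqref{GK} they have at most a simple pole at $1$, and they are holomorphic at $2,3,\dots$. So near $\chi_0$, the operator $qM(w,\chi)$ is $q_w$ times a holomorphic operator.

The singularities of $E$ are those of \eqref{const} (see \cite[I.4.10]{MW}), so $qE$ is holomorphic at $\chi_0$. Put
\[\partial F=\Big(\prod_{a\in\Phi_0^+}a(x)^{-1}\sum_{v\in W_0}\operatorname{sgn}(v)F(vx)\Big)\Big|_{x=0}.\]
This functional kills $\mf I$, and $(p,p')\mapsto\partial(pp')$ is a perfect pairing modulo $\mf I$. For a holomorphic germ $\varphi(\chi)$ with values in $\mc V$, we obtain an automorphic form
\[\mc E(\varphi)=\partial\big(qE(\varphi(\chi),\chi)\big).\]
The term of \eqref{const} indexed by $w$ contributes only if $q_w\notin\mf I$. By Lemma \ref{euler} and Langlands' criterion \cite[I.4.11]{MW}, the form $\mc E(\varphi)$ is square integrable.

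\emph{Nonvanishing.} Put $B=qM(w_0,\cdot)$, with $w_0$ the long element. Write $w_0=w_1v_0$, with $v_0$ the long element of $W_0$. The operator $M(v_0,\chi_0)$ is invertible. By \eqref{GK}, the value of $qM(w_1,\cdot)$ at $\chi_0$ is a nonzero multiple of the convergent integral $M_{\infty,2}(w_1,\chi_0)$.

That integral is nonzero. At $\infty$ it is a nonzero multiple of a product of factors $\Gamma(z/2)/\Gamma((z+1)/2)$ with $z>0$. At $2$ we may use a function with small support in the cell of integration. So there is $\varphi_0\in\mc V$ with $B(\chi_0)\varphi_0\ne0$.

For $v\in W_0$ put $\sigma(v)=M(v,\chi_0)$, and let
\[U(\chi)=|W_0|^{-1}\sum_{v\in W_0}M(v,\chi)^{-1}\sigma(v).\]
Then $U(\chi_0)=1$ and $M(v,\chi)U(\chi)=U(v\chi)\sigma(v)$.

Suppose $\mc E(pU\varphi_0)=0$ for all polynomials $p$. Take the terms of \eqref{const} with $w\in w_0W_0$ and expand in powers of $X$. We find that
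\[\sum_{v\in W_0}g(vx)\,(BU)(v\chi)\,\sigma(v)\varphi_0\in\mf I\otimes\mc V\]
for every homogeneous polynomial $g$. Taking the term of lowest degree, we may replace $BU$ by $B(\chi_0)$. The resulting relation holds for all $g$ by linearity.

The quotient by $\mf I$ is the regular representation of $W_0$, so we can choose $g$ whose translates are independent modulo $\mf I$. This gives $B(\chi_0)\varphi_0=0$, a contradiction.

A nonzero $\mc E(\varphi)$ generates a unitary module that contains $\mu_\delta$ and has infinitesimal character $\chi_0/2$. So $J(\chi_0)$ is unitary.
\end{proof}

\section{Translation Functors and the Dual Group}

In this section $\chi_0$ is any real parameter. Let $\Lambda$ be the translate of twice the weight lattice of $G$ that contains $\chi_0$. Call $a\in\Phi$ \emph{even} or \emph{odd} if $a(\chi_0)$ is an even or odd integer. The even and odd roots together form a root system $\Phi'$. The even ones are the integral coroots for $\chi_0/2$.

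For $\eta\in\Lambda$, write $W_\eta$ for its stabilizer and $\delta_\eta$ for the twist of $\delta$ by the weight $(\eta-\chi_0)/2$.

\subsection{Systems of lattices}
Let $S$ be the ring of formal power series in $x\in\mf a^*_{\mathbb C}$.

\begin{definition}
A \emph{system of lattices} is a finite dimensional vector space over the fraction field of $S$, together with a free $S$-lattice $\mc L_D$ for each chamber $D$. We require that $\mc L_D$ and $\mc L_{D'}$ agree after inverting the odd roots that separate $D$ from $D'$.
\end{definition}

A free lattice is the intersection of its localizations at primes of height one. Therefore a system is determined by any one pair $\mc L_D,\mc L_{-D}$. Given $\eta$, we write $\mc L^\pm=\mc L_{\pm D}$, where $\eta\in\overline D$.

Let $\widehat I_D(\eta)$ be the principal series over $S$ with parameters $\delta_\eta$ and $\eta+x$. Let $\ms F$ be a functor, on modules with generalized infinitesimal character $\eta/2$, given by translation functors followed by the multiplicity space of a $\tu K$-type. Each $\ms F(\widehat I_D(\eta))$ is a summand of a finite free $S$-module, hence is free. The operators $R_{D'|D}$ identify their generic fibres. By \eqref{rankone} we get a system of lattices, called the system of $\ms F$. The group $W_\eta$ acts on it semilinearly.

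\subsection{Translation}
Write $\psi_{\eta'}^{\eta}$ for the translation functor from infinitesimal character $\eta'/2$ to $\eta/2$. We recall its effect on principal series (see \cite[Chapter 7]{V1}). Suppose $\eta$ is regular and $\eta'$ is in the closure of its chamber for the even roots. Then $\psi_\eta^{\eta'}\widehat I_D(\eta)\cong\widehat I_D(\eta')$, and $\psi_{\eta'}^{\eta}\widehat I_D(\eta')$ is filtered by the $\widehat I_D(v\eta)$ with $v\in W_{\eta'}$.

\begin{lemma}\label{moves}
Let $\ms F$ be a functor at $\eta$ with system $(\mc L_D)$. The system $(\mc L'_D)$ of $\ms F\circ\psi_{\eta'}^\eta$ is as follows.

(a) If $\eta'$ is regular and $\eta$ is in the closure of its $\Phi'$-chamber, then $\mc L'_D=\mc L_D$.

(b) Suppose $\eta$ and $\eta'$ are regular, and their $\Phi'$-chambers are adjacent across an odd root $a$ with $a(\eta)>0$. Then $\mc L'_D=a^{-1}\mc L_D$ if $a>0$ on $D$, and $\mc L'_D=\mc L_D$ otherwise.

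(c) If $\eta$ is regular and $\eta'$ is in the closure of its $\Phi'$-chamber, then
\[\mc L'^{\pm}=S\otimes_{S^{W_{\eta'}}}\mc L^\pm,\]
with $W_{\eta'}$ acting on the first factor.
\begin{proof}
Put $\psi=\psi_{\eta'}^\eta$. By generic irreducibility, the intertwining operators between two of the $\widehat I_D(\eta)$ form a free $S$-module of rank one. For chambers adjacent across a root $b$, formula \eqref{rankone} shows that a generator is $R_{D'|D}$ if this has no pole, and $bR_{D'|D}$ otherwise. Up to sign, the generators in the two directions have product $b$ if $b$ is odd, and $1$ if not.

In cases (a) and (b), $\psi$ sends each generator to a multiple of a generator. The product is preserved, so the multiples are units. Thus $\psi(R_{D'|D})$ is a unit times $R_{D'|D}$, apart from a factor $a^{\pm1}$ across $a$ in case (b). By \eqref{cocycle} the units form a cocycle, and they can be absorbed in the isomorphisms $\psi\widehat I_D(\eta')\cong\widehat I_D(\eta)$. This proves (a) and (b).

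For (c), put $W'=W_{\eta'}$ and take $\eta\in D$. No odd root separates $D$ from $vD$ for $v\in W'$. So the operators $R_{\pm D|\pm vD}\circ v$ define a semilinear action of $W'$ on $\widehat I_{\pm D}(\eta')$. Since $r_a(0)=s_a$, the action is trivial at $x=0$. Lifting a basis to invariant vectors gives
\[\widehat I_{\pm D}(\eta')=S\otimes_{S^{W'}}Y^\pm,\]
where $Y^\pm$ is the submodule of invariants.

The module $\psi\widehat I_{\pm D}(\eta')$ has some $\widehat I_{\pm D}(v\eta)$ as a quotient. Twisting by $v$, we get a surjection $S\otimes_{S^{W'}}\psi Y^\pm\to\widehat I_{\pm D}(\eta)$. Since $\eta$ is regular, the completed center of $U(\mf g)$ acts on the target through all of $S$. Hence $\psi Y^\pm$ already maps onto the target. On each $\tu K$-type the ranks over $S^{W'}$ agree, so $\psi Y^\pm\cong\widehat I_{\pm D}(\eta)$.

It remains to identify the map $\psi Y^+\to\psi Y^-$. Let $d$ be the product of the odd roots positive on $D$; it is $W'$-invariant. At both $\eta$ and $\eta'$, the operators $R_{-D|D}$ and $dR_{D|-D}$ are generators with product $d$. As before, $\psi$ preserves them up to units.
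\end{proof}
\end{lemma}

\begin{definition}
A \emph{test functor} is a functor at $\chi_0$ obtained from some $\Hom_{\tu K}(\mu_{\delta_\eta},\cdot)$ at $\eta\in\Lambda$ by a sequence of the operations (a), (b), (c), ending with (c).
\end{definition}

\begin{lemma}\label{faithful}
Let $V\ne0$ be a Harish-Chandra module with the central character of $\delta$ and generalized infinitesimal character $\chi_0/2$. Then some test functor is nonzero on $V$.
\begin{proof}
Every $K$-type occurs in a finite dimensional representation of $G$. So $V\otimes F$ contains $\mu_\delta$ for some irreducible finite dimensional $F$, which must be trivial on $Z(G)$.

By \cite{BG}, each indecomposable summand of the functor $F\otimes\cdot$ is a summand of a composite of the following form. First translate off the walls, then apply wall-crossing functors for the walls of a fixed chamber of the even roots, and then translate to a point in the closure of that chamber.

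Using (a) and (b), we can move inside this chamber to a $\Phi'$-chamber bordering any given wall. There the wall-crossing functor is a composite of (a) and (c).
\end{proof}
\end{lemma}

\subsection{Sheaves on the dual flag variety}
Let $\ms G$ be a connected reductive group with Lie algebra $\bigoplus_{k\in\mathbb Z}\gd_k$ and simply connected derived group. The grading is that of $\chi_0$, and the roots of $\ms G$ are $\Phi'$. Let $\ms K$ be the connected subgroup with Lie algebra $\bigoplus\gd_{2k}$. It is a symmetric subgroup, so it has finitely many orbits on each flag variety.

Since $\Phi$ is simply laced, there is a rational weight $\kappa$ with $\la\kappa,a^\vee\ra=a(\chi_0)/2$ for all $a\in\Phi'$. It is integral exactly on the even roots. We replace $\ms K$ by a connected finite cover on whose maximal torus $\ms T$ the weight $\kappa$ is a character. The completion of $H^*_{\ms T}(pt)$ is $S$, and we tensor all $\ms T$-equivariant cohomology with $S$.

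For $\eta\in\Lambda$, let $x_\eta$ be the parabolic subalgebra with roots $\{a\in\Phi'\mid a(\eta)\geq0\}$, and let $\ms X_\eta$ be its flag variety. We regard its Levi factor $\ms G_\eta$ as a subgroup of $\ms K$. Modulo integral weights, $\kappa$ is a weight of $x_\eta$ and so defines a twist on $\ms X_\eta$. Let $\mc D_\eta$ be the $\ms K$-equivariant derived category of constructible sheaves with this twist.

Let $\mf v$ be the sum of the root spaces for the odd roots negative on $\eta$. Let $\mf v_D\subset\mf v$ be the sum of those whose roots are positive on $D$. The open cell around $x_\eta$ is the product of a unipotent subgroup of $\ms K$ and the slice $\exp(\mf v)x_\eta$, and the twist is trivial on it. So $\mc F\in\mc D_\eta$ restricts to a $\ms G_\eta$-equivariant complex on $\mf v$.

Consider the equivariant cohomology with supports
\[\mc L_D(\mc F)=H^*_{\ms T,\mf v_D}(\mf v,\mc F).\]
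If these modules are free, the localization theorem makes them a system of lattices, with generic fibres identified by enlarging supports. The lattices $\mc L^+$ and $\mc L^-$ are the costalk and the stalk at $0$.

\begin{proposition}\label{model}
The system of any test functor is isomorphic to $(\mc L_D(\mc F))$ for some $\mc F\in\mc D_{\chi_0}$, compatibly with the action of $W_{\chi_0}$.
\begin{proof}
The functor $\Hom_{\tu K}(\mu_{\delta_\eta},\cdot)$ has $\mc L_D=S$ for all $D$. So does the rank one local system on the closed orbit $\ms Kx_\eta$, which exists by the choice of $\kappa$. It suffices to imitate the three operations of Lemma \ref{moves}.

(a) Pull back along $\ms X_{\eta'}\to\ms X_\eta$. The complex on $\mf v$ does not change.

(b) Since $\la\kappa,a^\vee\ra\notin\mathbb Z$, the intertwining functor for this wall is an equivalence $\mc D_\eta\to\mc D_{\eta'}$, and likewise for $\ms T$-equivariant categories. Let $\Delta_D$ be the extension by zero of the rank one local system on the orbit of $x_\eta$ under the Borel subgroup defined by $D$. Define $\Delta'_D$ in the same way from $x_{\eta'}$. The intertwining functor sends $\Delta_D$ to $\Delta'_D$, up to shift (see \cite{BB}, \cite[\S3]{LY}).

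By the product decomposition of the open cell, $\Hom^*_{\ms T}(\Delta_D,\mc F)\cong\mc L_D(\mc F)$. So the modules $\mc L_D$ do not change, and we need only compare the maps between them.

Let $D$ and $D'$ be adjacent across $b\in\Phi'$. The two orbits are affine spaces, closed in the open cell, and one is a hypersurface in the other. Hence $\Hom^*_{\ms T}(\Delta_{D'},\Delta_D)$ is free of rank one, generated by the restriction map or the Gysin map. An equivalence preserves these generators up to constants.

The map $\mc L_D\to\mc L_{D'}$ induced by the generator is the identification of generic fibres, multiplied by $1$ or by $\pm b$. Which of these occurs depends only on the parity of $b$ and on its signs on $D$ and $\eta$. For $b$ odd and positive on $D$, the multiplier is $1$ exactly when $b(\eta)>0$. Only the sign of $a$ changes from $\eta$ to $\eta'$, so we get the rule of Lemma \ref{moves}(b).

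(c) Push forward along $\ms X_\eta\to\ms X_{\eta'}$. Over the slice this map is $\ms G_{\eta'}\times_{\ms B}\mf v\to\mf v$, with $\ms B$ a Borel subgroup of $\ms G_{\eta'}$. So the new $\ms G_{\eta'}$-equivariant costalk and stalk are $\mc L^\pm(\mc F)$. The $\ms T$-equivariant ones are therefore $S\otimes_{S^{W_{\eta'}}}\mc L^\pm(\mc F)$, as required.

To see that every new $\mc L_D$ is free, filter $\ms G_{\eta'}/\ms B$ by the orbits of the Borel subgroup of $\ms G_{\eta'}$ defined by $D$. This subgroup preserves $\mf v_D$. The orbit indexed by $v\in W_{\eta'}$ contributes a twist of the free module $\mc L_{v^{-1}D}(\mc F)$. The connecting maps vanish after localization, hence they vanish.
\end{proof}
\end{proposition}

\section{Complementary Series}

Fix a Lie triple $(e,h,f)$ with centralizer $\mf z$. We arrange that $\mf a^*_{\mathbb C}$ contains $h$ and a Cartan subalgebra $\mf c$ of $\mf z$. Write
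\[\gd=\bigoplus_{m\geq0}M_m\otimes V_m,\]
where $V_m$ is the representation of $\mf{sl}_2$ of dimension $m+1$ and $M_m$ is a $\mf z$-module.

\begin{definition}
Let $k$ be a positive odd integer. A \emph{$k$-wall} is a hyperplane $\beta(\nu)=m/2+k$ in $\mf c$, where $\beta$ is a weight of $M_m$. A \emph{wall} is a $k$-wall for some $k$.
\end{definition}

For the grading by $h/2+\nu$, we have $[e,\gd_{k-1}]=\gd_k$ exactly when $\nu$ lies on no $k$-wall. In particular, $e$ is generic in $\gd_1$ exactly when $\nu$ lies on no $1$-wall.

Let $L$ be the Levi subgroup whose coroots are the elements of $\Phi$ vanishing on $\mf c$. Fix positive roots for $L$ that make $h$ dominant. A parabolic subgroup $P$ with Levi factor $L$ determines chambers $D_P^+$ and $D_P^-$, which are positive and negative for $L$ respectively.

The operator $A=R_{D_P^-|D_P^+}(h/2+\nu)$ does not depend on $P$ or on $\nu\in\mf c$. Its image $\mc X\subset\mc H$ carries the representation $X_P(\nu)$ induced from $J_L(h/2)\otimes e^{\nu/2}$. This has $J(h/2+\nu)$ as a constituent. By Theorem \ref{unip}, the space $\mc X$ has an induced positive definite inner product.

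Define rational operators $R_{P'|P}(\nu):X_P(\nu)\to X_{P'}(\nu)$ by
\[R_{P'|P}(\nu)A=R_{D_{P'}^-|D_P^+}(h/2+\nu).\]
We embed $W(\mf z)$ in $W$ by choosing the representatives that preserve the positive roots of $L$. They fix $h$, commute with $A$, and act unitarily on $\mc X$. The relations \eqref{cocycle} hold for the $R_{P'|P}$. Put
\[R_P(w,\nu)=R_{P|wP}(w\nu)\circ w,\qquad w\in W(\mf z).\]

\begin{theorem}\label{key}
Suppose $\nu_0\in\mf c$ is real and lies on no wall.

(1) Every $R_{P'|P}(\nu)$ is regular, and hence invertible, at $\nu_0$.

(2) If $w\in W(\mf z)$ fixes $\nu_0$, then $R_P(w,\nu_0)=1$.
\begin{proof}
Put $\chi_0=h/2+\nu_0$. Test functors are exact, and by Lemma \ref{faithful} they jointly detect nonzero morphisms. Applying this modulo powers of the maximal ideal, we see that they also detect divisibility of a formal family of morphisms. So it suffices to prove both statements after applying a test functor. Let $\mc F$ be the complex given by Proposition \ref{model}.

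\emph{Step 1.} The element $e\in\gd_1$ defines a linear function $\ell$ on $\mf v$, that is, a conormal vector to $\ms Kx_{\chi_0}$ at $x_{\chi_0}$. By hypothesis $[e,\gd_{k-1}]=\gd_k$ for all positive odd $k$. So the $\ms K$-orbit of this conormal vector is open in the conormal bundle, and has dimension $\dim\ms X_{\chi_0}$.

The closure of the conormal bundle of any other orbit is $\ms K$-stable, irreducible, and of this same dimension. It therefore cannot contain our vector. Hence $(v,\ell)$ is not in the singular support of $\mc F|_{\mf v}$ for small $v\ne0$.

Put $Z=\{\operatorname{Re}\ell\geq0\}\subset\mf v$ and $\mc G=R\Gamma_Z(\mc F|_{\mf v})$. By the definition of singular support \cite[\S5.1]{KS},
\begin{equation}\label{van}
\mc G_v=0\quad\text{for small $v\ne0$ with $\ell(v)=0$.}
\end{equation}

\emph{Step 2.} Let $\ms C\subset\ms T$ be the torus with Lie algebra $\mf c$. It fixes $\ell$. Each $P$ gives a decomposition $\mf v=\mf v_P\oplus\mf v^0\oplus\mf v_{\bar P}$ into positive, zero and negative weights of $\ms C$. The function $\ell$ vanishes on $\mf v_P$ and $\mf v_{\bar P}$. We have
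\[\mf v_{D_P^+}=\mf v_P,\qquad\mf v_{D_P^-}=Y_P:=\mf v_P\oplus\mf v^0.\]
For a closed $\ms C$-stable set $Y\subset\mf v$, write $\Gamma(Y)$ for the $\ms C$-equivariant cohomology of the stalk at $0$ of $R\Gamma_Y(\mc F|_{\mf v})$. We claim that
\begin{equation}\label{iso}
\Gamma(Y_P\cap Z)\longrightarrow\Gamma(Z)\quad\text{is an isomorphism.}
\end{equation}

This can be checked without equivariance. The cone is the limit of the cohomology of $\mc G$ on the sets $B\times(B'\smallsetminus0)$, where $B\subset Y_P$ and $B'\subset\mf v_{\bar P}$ are small balls. A real one-parameter subgroup of $\ms C$ expands $\mf v_{\bar P}$ and maps $B$ into itself, and $\mc G$ is constant along its orbits.

Following this flow, we may replace $B'\smallsetminus0$ by a small sphere $\Sigma\subset\mf v_{\bar P}$. Shrinking $B$ then gives $H^*(\Sigma,\mc G)$, which is zero by \eqref{van}. This proves \eqref{iso}.

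\emph{Step 3.} A one-parameter subgroup of $\ms T$ contracts $\mf v$ to $0$, and the lattices $\mc L_D$ are free. So the restrictions of $\mc L_{D_P^+}$ and $\mc L_{D_P^-}$ to $\mf c$ are the completions of $\Gamma(\mf v_P)$ and $\Gamma(Y_P)$. Consider
\begin{equation}\label{comp}
\Gamma(\mf v_P)\longrightarrow\Gamma(Z)\xleftarrow{\ \sim\ }\Gamma(Y_{P'}\cap Z)\longrightarrow\Gamma(Y_{P'}).
\end{equation}
All arrows commute with the maps to $\Gamma(\mf v)$, and $\Gamma(Y_{P'})\to\Gamma(\mf v)$ is an isomorphism at the generic point of $\mf c$. So the composite \eqref{comp} is the operator induced by $R_{D_{P'}^-|D_P^+}$. This operator therefore has no pole, which proves (1).

\emph{Step 4.} Setting $\nu=\nu_0$ means forgetting equivariance in \eqref{comp}. The element $w$ has a representative $n$ in the identity component of the centralizer of $(e,h,f,\nu_0)$. This connected group preserves $Z$, so $n$ acts trivially on $\Gamma(Z)$.

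A representative of $w$ normalizing $\ms T$ differs from $n$ by an element of the centralizer of $\ms C$ in $\ms G_{\chi_0}$. That centralizer is connected and preserves $\mf v_{wP}$. So $w$ and $n$ induce the same map $\Gamma(\mf v_P)\to\Gamma(\mf v_{wP})$.

Hence this map commutes with the maps to $\Gamma(Z)$. By \eqref{comp} we get $R_{P|wP}(\nu_0)Aw=A$. Since $w$ commutes with $A$, this is (2).
\end{proof}
\end{theorem}

Suppose that $\nu$ is real and lies on no wall, and that $w\nu=-\nu$ for some $w\in W(\mf z)$. Put
\[B_P(\nu)=R_P(w,\nu):X_P(\nu)\to X_P(-\nu).\]
Theorem \ref{key} and \eqref{cocycle} give the following.

\begin{corollary}\label{form}
The operator $B_P(\nu)$ is independent of $w$ and defines a nondegenerate invariant Hermitian form on $X_P(\nu)$. The forms for different $P$ are congruent, and $B_P(0)=1$. The signature on each $\tu K$-type is constant along any path in $\{w\nu=-\nu\}$ that meets no wall.
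\end{corollary}

\section{Small Parameters}

Put $\Omega=\{\chi\mid |\operatorname{Re}a(\chi)|<3\text{ for all }a\in\Phi\}$. In this region the zeros and poles in \eqref{rankone} are those of the Hecke algebra.

\begin{theorem}\label{small}
If $\chi\in\mc U\cap\Omega$, then $J(\chi)$ is unitary.
\end{theorem}

Let $\mc A$ be obtained from the polynomials on $\mf a^*_{\mathbb C}$ by inverting $a-j$ for all $a\in\Phi$ and odd $j\geq3$. Let $\HH_{\mc A}$ be the corresponding central localization of $\HH$. It acts on every finite dimensional $\HH$-module with central character in $\Omega$.

Fix a $\tu K$-type $\tau$, and put $E=\Hom_{\tu K}(\tau,\mc H)$ and $\mc B=\mc A\otimes E$. Let $D$ be the positive chamber and $R(w,\chi)=wR_{w^{-1}D|D}(\chi)$. Then $W$ acts on rational functions with values in $E$ by $(w\varphi)(w\chi)=R(w,\chi)\varphi(\chi)$. The Demazure--Lusztig formulas
\[\varphi\cdot p=p\varphi,\qquad\varphi\cdot t_{s_a}=\frac{\varphi+(a-1)s_a\varphi}{a}\]
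define a right action of $\HH_{\mc A}$ on these functions.

This action preserves $\mc B$. Indeed, the factor $a-1$ removes the only pole of $s_a\varphi$ that is not allowed in $\mc A$, and the numerator vanishes on $a=0$. Note that $\mc B\otimes X(\chi)=E$, by evaluation at $\chi$. Here and below, tensor products with $\mc B$ are over $\HH_{\mc A}$.

\begin{lemma}\label{bimod}
(1) The module $\mc B$ is projective and has a perfect Hermitian form with values in $\HH_{\mc A}$. So a nondegenerate invariant Hermitian form on a module $X$ induces a nondegenerate Hermitian form on $\mc B\otimes X$.

(2) Suppose $\chi\in\Omega$ and $\pi(\chi)$ is Hermitian, with its form positive on the spherical vector. Then $\mc B\otimes\pi(\chi)$ is isometric to $\Hom_{\tu K}(\tau,J(\chi))$, where the invariant form on $J(\chi)$ is positive on $\mu_\delta$.
\begin{proof}
(1) Let $r$ be the rank. The algebra $\HH$ has global dimension at most $r$, because its associated graded algebra is $\mathbb C[\mf a^*_{\mathbb C}]\rtimes W$. Localize at a maximal ideal of the center. Then $\mc B$ is free over the center, and dividing by a regular system of parameters increases its projective dimension by $r$. So $\mc B$ is projective.

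Put $(\varphi,\varphi')(\chi)=\la\varphi(\chi),\varphi'(-\bar\chi)\ra$, and let $\epsilon=|W|^{-1}\sum t_w$. Over the fraction field of the center, $\HH$ is a matrix algebra and $\epsilon$ has rank one. The functions with $\varphi\epsilon=\varphi$ are the $W$-invariant ones. Hence there is a unique Hermitian form $b$ over this matrix algebra such that
\[b(\varphi y,\varphi'y')=y'^*b(\varphi,\varphi')y,\]
and $b(\varphi,\varphi')=|W|(\varphi,\varphi')\epsilon$ for invariant $\varphi,\varphi'$.

For generic $\chi$, the values of invariant functions span $E$. So the pairing induced by $b$ between $\mc B\otimes X(\chi)=E$ and $\mc B\otimes X(-\bar\chi)=E$ is the inner product of $E$. It follows that
\[b(\varphi,\varphi')=\sum_{w\in W}t_w\,(\varphi,\varphi't_w)\]
for all $\varphi,\varphi'$. The lattice $\mc B$ is self-dual for $(\ ,\ )$ and stable under the $t_w$. Hence it is self-dual for $b$.

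(2) Take $\operatorname{Re}\chi$ dominant and $w\chi=-\bar\chi$. The spherical vector generates $X(\chi)$, so the invariant elements of $\mc B$ take all values in $E$ at $\chi$, and they span $\mc B\otimes\pi(\chi)$. On them the form is a positive multiple of
\[(\varphi,\varphi')(\chi)=\la\varphi(\chi),R(w,\chi)\varphi'(\chi)\ra.\]
The nondegenerate quotient of this form on $E$ is $\Hom_{\tu K}(\tau,J(\chi))$.
\end{proof}
\end{lemma}

\begin{proof}[Proof of Theorem \ref{small}]
For a Hermitian module $X$, let $s(X)$ be the positive index minus the negative index of $\mc B\otimes X$.

First let $Y$ be irreducible and antitempered, with real central character $h/2\in\Omega$. In a simply laced simple Lie algebra, the only distinguished orbits with all $|a(h)|<6$ are the principal orbits of $A_1$ and $A_2$. So $e$ is principal in a Levi subalgebra.

By (H3), $Y$ is a summand of the member at $\nu=0$ of the unitary family induced from the trivial module twisted by imaginary $\nu$. The generic member is $\pi(h/2+\nu)$, and $J(h/2+\nu)$ is unitary by Theorem \ref{unip} and unitary induction. By Lemma \ref{bimod} and continuity, $s(Y)=\dim\mc B\otimes Y$.

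Now apply Vogan's deformation argument \cite{V2}, as adapted in \cite{BM1}, using standard modules induced from antitempered ones. The argument scales the continuous parameter of a standard module to zero and records the Jantzen filtrations on the way. It stays in $\Omega$, because $\Omega$ is convex and $h/2-\nu$ is conjugate to $-(h/2+\nu)$.

By Lemma \ref{bimod}(1), the functor $\mc B\otimes\cdot$ is exact and commutes with Hermitian duality. So it preserves Jantzen filtrations and their forms, just as the multiplicity space of a $W$-type does. We obtain integers $n_Y$, indexed by the modules $Y$ above, such that
\[s(\pi(\chi))=\sum n_Ys(Y),\]
and such that the $W$-signature character of $\pi(\chi)$ is $\sum n_YY|_W$.

In the same way, expanding $\pi(\chi)$ in standard modules gives integers $m_Y$ with
\[\dim\mc B\otimes\pi(\chi)=\sum m_Y\dim\mc B\otimes Y,\qquad\pi(\chi)|_W=\sum m_YY|_W.\]
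Since $\pi(\chi)$ is unitary, (H2) gives $n_Y=m_Y$. So $\mc B\otimes\pi(\chi)$ is positive definite for every $\tau$, and we conclude by Lemma \ref{bimod}(2).
\end{proof}

\section{Exhaustion of $\mc U$}

We resume the notation of Section 5, and let $\Or$ be the orbit of $e$. Let $\mc U(\Or)$ be the set of real $\nu\in\mf c$ that lie on no $1$-wall and satisfy $h/2+\nu\in\mc U$. Up to conjugacy, every element of $\mc U$ arises in this way.

\subsection{The classification}
Let $\mc C(\mf z)$ be the set of real $\nu$ for which the principal series of the graded Hecke algebra of $\mf z$ is irreducible and unitary. Let $w_{\mf z}$ be the long element of $W(\mf z)$. We set aside two lists of orbits, which together contain the simply laced exceptions named in \cite{BC}:
\begin{itemize}
\item[(I)] $4A_1$, $A_2+2A_1$ and $A_2+3A_1$, in $E_7$ and $E_8$;
\item[(II)] $A_4+A_2+A_1$, $A_4+A_2$, $D_5(a_1)+A_1$, $D_4(a_1)+A_2$ and $A_3+2A_1$, in $E_8$.
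\end{itemize}
We need the following parts of the classification. See the main theorem, Section 3 and the tables of \cite{BC}, and see \cite{Ba2} for classical groups.

\begin{theorem}[Barbasch--Ciubotaru]\label{class}
(1) Let $\mf z$ be simple. The dominant part of $\mc C(\mf z)$ is a union of convex regions in $\{w_{\mf z}\nu=-\nu\}$. Each region contains a point killed by a root, and all roots are less than $2$ on it. One region is defined by all roots being less than $1$; in types $A$ and $C$ it is the only one. For reductive $\mf z$ one takes the product over the simple factors, with central component zero.

(2) If $\Or$ is in neither list, then $\mc U(\Or)=\mc C(\mf z)$ in the coordinates of the tables, which may contract a simple factor by a scalar.

(3) For the listed orbits, $\mc U(\Or)\subset\mc C(\mf z)$, except for $4A_1$ in $E_8$. In that case $\mf z=\mf{sp}_8$, and the coordinates $0\le\nu_1\le\dots\le\nu_4$ satisfy $\nu_4<1$ and $\nu_2+\nu_3<1$. For list (I), the set $\mc U(\Or)$ is open and $w_{\mf z}=-1$.
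\end{theorem}

\begin{lemma}\label{paths}
Let $\nu\in\mc U(\Or)$ be dominant and nonzero.

(a) If $\Or$ is in list (I), then $h/2+\nu\in\Omega$.

(b) Otherwise $\nu$ is joined to a point killed by a root of $\mf z$ by a segment in $\mc U(\Or)\cap\{w_{\mf z}\nu=-\nu\}$ that meets no wall.
\begin{proof}
The centralizers $\mf z$ and modules $M_m$ used below are tabulated in \cite{LT}.

(a) For $E_8$ the modules are given in Table 1, labelled by their dimensions.

\begin{table}[h]
\caption{}
\begin{tabular}{c|c|c|c|c|c}
$\Or$&$\mf z$&$M_1$&$M_2$&$M_3$&$M_4$\\\hline
$4A_1$&$C_4$&$48$&$27+1$&$8$&$0$\\
$A_2+2A_1$&$B_3A_1$&$(8,4)$&$(7,3)+(1,5)+(1,1)$&$(8,2)$&$(1,3)$\\
$A_2+3A_1$&$G_2A_1$&$(14,2)$&$(27,1)+(1,1)$&$(7,2)$&$(7,1)$
\end{tabular}
\end{table}

On $\mc C(A_1)$ the weights of $2$ are less than $\frac12$. On $\mc C(B_3)$ the weights of $7$ and $8$ are less than $1$, and on $\mc C(G_2)$ the weights of $7$ are less than $1$ (see \cite[\S3]{BC}). With Theorem \ref{class}(3), this gives $\beta(\nu)+m/2<3$ for every weight $\beta$ of every $M_m$. The same bounds hold in the Levi subalgebra $E_7$.

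(b) Suppose first that $\Or$ is in neither list. The segment exists by Theorem \ref{class}. It suffices to show that $\beta(\nu)<m/2+3$ on $\mc U(\Or)$, for each weight $\beta$ of $M_m$.

Write $\nu=\nu'+\nu''$, where $\nu''$ is the component in the factors of types $A$ and $C$. The segment from $0$ to $\nu'/2+\nu''$ lies in $\mc U(\Or)$, so it meets no $1$-wall. Hence
\[\beta(\nu'/2+\nu'')<m/2+1,\]
and we need only check that $\beta(\nu'/2)\le2$.

All roots of $\mf z$ are less than $1$ on $\nu'/2$. In type $D$ its coordinates are therefore at most $1$, which suffices. In type $E$ the remaining factors have Dynkin index one, and their sum is one of
\[G_2,\ 2G_2,\ B_3,\ B_4,\ B_5,\ B_6,\ D_4,\ D_6,\ F_4,\ E_6,\ E_7,\ E_8.\]
The vertices of their fundamental alcoves have squared length at most $2$, when roots of $\gd$ have squared length $2$. So $\beta(\nu'/2)\le2$ by the Cauchy--Schwarz inequality.

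Now let $\Or$ be in list (II). All weights of $\gd$ are less than $3$ on $\mc C(\mf z)$, so only $1$-walls can meet it. None does for $D_4(a_1)+A_2$ or $A_3+2A_1$. For the other three orbits $\mf z$ is $A_1$ or $2A_1$, and the dominant part of $\mc C(\mf z)$ is $0\le\nu_i<\frac12$. The walls meeting it are
\[
\begin{array}{ll}
A_4+A_2+A_1:&5\nu_1=\tfrac32,\\
A_4+A_2:&5\nu_1\pm\nu_2=2,\\
D_5(a_1)+A_1:&4\nu_1\pm\nu_2=\tfrac32.
\end{array}
\]
The only regions with no point killed by a root are $\nu_1>\frac3{10}$ in the first case and the region between the two walls in the other cases. Each is separated from the region of $0$ by one wall of multiplicity one, and is not unitary by the tables of \cite{BC}. The other regions are convex, and unitarity of $\pi(h/2+\nu)$ is constant on each of them.
\end{proof}
\end{lemma}

\subsection{Proof of the main theorem}
By Lemma \ref{paths}, no point of $\mc U(\Or)$ lies on a wall. So the form $B_P(\nu)$ is defined on all of $\mc U(\Or)$. Since $J(h/2+\nu)$ is a constituent of $X_P(\nu)$, Theorem \ref{main} follows from a stronger statement.

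\begin{theorem}
If $\nu\in\mc U(\Or)$, then $B_P(\nu)$ is positive definite. Thus the whole induced representation $X_P(\nu)$ is unitary.
\begin{proof}
We use induction on the semisimple rank. Since $B_P(0)=1$, we may assume that $\nu$ is nonzero and dominant.

Suppose $\Or$ is in list (I). For generic $\nu$ in the open set $\mc U(\Or)$, the representation $X_P(\nu)$ is irreducible and equals $J(h/2+\nu)$. It is unitary by Lemma \ref{paths}(a) and Theorem \ref{small}. The operator $B_P(\nu)$ is $1$ on $\mu_\delta$, so it is positive. By Corollary \ref{form} it is positive on all of $\mc U(\Or)$.

In the other cases, Lemma \ref{paths}(b) and Corollary \ref{form} allow us to assume that the centralizer $\mf z^\nu$ has a root. Let $y\in\mf c$ be the sum of its positive coroots. The centralizer of $y$ corresponds to a proper Levi subgroup $G'\supset L$.

Choose $w\in W(\mf z)$ with $w\nu=-\nu$ that preserves the positive roots of $\mf z^\nu$. Then $w$ fixes $y$, so it lies in the Weyl group of $\mf z^y$. This algebra is the centralizer of our triple in the dual Lie algebra of $G'$. Choose $P$ inside a parabolic subgroup with Levi factor $G'$.

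By Corollary \ref{form} we may compute the form with this $w$ and this $P$. It is then unitarily induced from the corresponding form for $G'$. By induction, it suffices to show that $\nu$ lies in the set $\mc U(\Or)$ for $G'$. It lies on no $1$-wall for $G'$, so we need only check that the spherical Hecke module $\pi'$ for $G'$ with parameter $h/2+\nu$ is unitary.

Every component of the centralizer of $(e,h,f,\nu)$ contains an element that preserves $\mf c$ and the positive roots of $\mf z^\nu$. Such an element fixes $y$. By (H1), the unitary module $\pi(h/2+\nu)$ is induced irreducibly from $\pi'$.

The module $\pi'$ is Hermitian, since $w$ belongs to the Weyl group of $G'$. Its induced form is a multiple of the definite form on $\pi(h/2+\nu)$. Hence $\pi'$ is unitary, and the proof is complete.
\end{proof}
\end{theorem}

\end{document}
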